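\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{Spectral Radii of Sparse Non-Hermitian Random Matrices\\ on the Optimal Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent By revealing a random permutation one value at a time and following the resulting Schur complements, we locate the spectral edge of three non-Hermitian ensembles: a deterministic matrix with permuted columns, the truncation of a random permutation matrix, and the sparse matrix with independent entries. The number of nonzero entries in a row may stay bounded. In particular, for every fixed $d\ge 2$, the second eigenvalue of a random $d$-regular digraph on $n$ vertices has modulus $\sqrt d+O(n^{-1/2+\ep})$ with probability tending to one. The same holds for the directed Erd\H{o}s--R\'enyi graph with any fixed mean degree $d>1$. The estimates are two-sided and hold for the next $n^{1/2-\ep}$ eigenvalues as well. The exponent $1/2$ is that of the Ginibre and truncated unitary ensembles.
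\end{abstract}

\section{Introduction}

The extreme eigenvalues of the Gaussian Hermitian ensembles fluctuate on the scale $n^{-2/3}$ [Tracy and Widom (1994, 1996)]. This behavior survives even when each row has a bounded number of nonzero entries. Friedman (2008) proves that the second eigenvalue of a random $d$-regular graph is $2\sqrt{d-1}+o(1)$. Huang, McKenzie and Yau (2024a, 2024b) reduce the error to $n^{-2/3+\ep}$ and then identify its distribution.

For non-Hermitian matrices the corresponding scale is $n^{-1/2}$, up to logarithms. Using the independence of the moduli found by Kostlan (1992), Rider (2003) obtains the limit law of the spectral radius of the Ginibre ensemble. Jiang and Qi (2017) do so for the spherical ensemble, for truncations of Haar unitary matrices and for products of Ginibre matrices, and they ask what remains true for non-Gaussian models. There are now several answers for dense matrices. For independent entries, Alt, Erd\H{o}s and Kr\"uger (2021) locate the spectral radius to within $n^{-1/2+\ep}$, and Cipolloni, Erd\H{o}s and Xu (2023) prove the Gumbel law in the complex case. Ratios of such matrices are treated by Chafa\"{\i}, Garc\'{\i}a-Zelada and Xu (2025) and Vianna (2026). He (2023) reaches the precision $n^{-1/2+\ep}$ for directed Erd\H{o}s--R\'enyi graphs whose mean degree grows like a power of $n$.

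In this paper we reach the same precision at bounded degree, where no moment comparison with a Gaussian model is available. Our starting point is the Schur complement formula in the following form.

\begin{lemma}\label{schur}(One step of elimination)
Let $S$ be a square matrix, $P$ a unitary matrix, and $u,v$ unit vectors with $Pu=v$. Assume $s:=u^*Sv\ne1$ and set
\begin{equation}\label{update}
S'=S+\frac{(Sv-u)(u^*S-v^*)}{1-s}-uv^*.
\end{equation}
Then $S'v=0$, $u^*S'=0$ and $\det(I-SP)=(1-s)\det(I-S'P)$.
\end{lemma}

Indeed, multiplying out shows that $S'=(I-uu^*)\big(S+\frac{Svu^*S}{1-s}\big)(I-vv^*)$. So $I-S'P$, restricted to $u^\perp$, is the Schur complement of the entry $1-s$ in $I-SP$.

The results for the three ensembles are stated in Subsections \ref{sub1}--\ref{sub3}. An outline of the proofs and a few comments follow them.

\subsection{Permuted Ensemble}\label{sub1}

Let $\pi$ be a uniform random permutation of $\{1,\dots,N\}$, and let $P$ be the permutation matrix with $P_{\pi(i),i}=1$. Let $B$ be a deterministic complex $N\times N$ matrix. We assume the following for some constants $K\ge2$ and $\kappa\in(0,1)$.

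\begin{itemize}
\item[(C1)] $\sum_{a,b}|B_{ab}|^2=N$. The operator norm of $B$ and the moduli of its row sums and column sums are at most $(\log N)^K$.
\item[(C2)] There is a matrix $B^\circ$ with $|B_{ab}-B^\circ_{ab}|\le N^{-\kappa}$ and $|B^\circ_{ab}|\le1-\kappa$ for all $a,b$. It has at most $KN$ nonzero entries in total, and at most $(\log N)^K$ in any row or column.
\item[(C3)] The number $\theta=\frac1N\sum_{a,b}B_{ab}$ satisfies $\big||\theta|-1\big|\ge\kappa$.
\end{itemize}

The first equality in (C1) is a normalization. Condition (C2) allows $B$ to be sparse, dense with small entries, or a sum of the two. A large mean $\theta$ produces an outlying eigenvalue, so we put $j_0=1$ if $|\theta|<1$ and $j_0=2$ if $|\theta|>1$.

\begin{theorem}\label{T1}
Let $z_1,\dots,z_N$ be the eigenvalues of $BP$, with $|z_1|\ge\dots\ge|z_N|$. For every $\ep\in(0,\frac12)$, the following hold as $N\to\infty$, uniformly over all $B$ satisfying (C1)--(C3).

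\noindent (a). $\displaystyle \PP\Big(\max_{j_0\le j\le N^{1/2-\ep}}\big||z_j|-1\big|\le N^{-1/2+\ep}\Big)\to1.$

\noindent (b). $\displaystyle \inf_{|\zeta|=1}\PP\Big(\min_{1\le j\le N}|z_j-\zeta|\le N^{-1/2+\ep}\Big)\to1.$
\end{theorem}

For sparse bistochastic $B$, this model is studied by Bordenave, Qiu and Zhang (2020). They prove an upper bound whose relative error decays like a power of $\log N$.

\subsection{Truncation of a Random Permutation: Regular Digraphs}\label{sub2}

Fix an integer $d\ge2$ and set $N=dn$. Split $\{1,\dots,N\}$ into $n$ blocks of size $d$, and let $H$ be the $N\times n$ matrix whose columns are the indicators of the blocks. Then
\begin{equation}\label{trunc}
A=H^*PH
\end{equation}
is the adjacency matrix of a random $d$-regular digraph in the configuration model. The columns of $d^{-1/2}H$ are orthonormal, so $A/d$ is the truncation of the unitary matrix $P$ to a subspace of dimension $n$. If $P$ is replaced by a Haar unitary matrix, we obtain the ensemble in Theorem 2 of Jiang and Qi (2017). Its spectral radius exceeds $d^{-1/2}$ by an amount of order $(n^{-1}\log n)^{1/2}$. The next theorem says that, apart from a factor $n^\ep$, the symmetric group does as well as the unitary group.

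\begin{theorem}\label{T2}
Fix $d\ge2$. Let $A$ be as in (\ref{trunc}), or let it be the adjacency matrix of a uniformly chosen simple $d$-regular digraph on $n$ vertices. Write its eigenvalues as $d=z_1\ge|z_2|\ge\dots\ge|z_n|$. Then, for every $\ep\in(0,\frac12)$,
\[
\PP\Big(\max_{2\le j\le n^{1/2-\ep}}\big||z_j|-\sqrt d\,\big|\le n^{-1/2+\ep}\Big)\to1 .
\]
\end{theorem}

The bound $|z_2|\le\sqrt d+o(1)$ is due to Coste (2021). Coste, Lambert and Zhu (2024) study sums of random permutation matrices through the characteristic polynomial, and Chen et al.\ (2024) give polynomial rates for norms of polynomials in such matrices. To our knowledge, no estimate on the scale $n^{-1/2+\ep}$ has been available for fixed $d$. The lower bound in Theorem \ref{T2} has no deterministic counterpart of Alon--Boppana type, because all nontrivial eigenvalues of a de Bruijn digraph vanish; see Parzanchevski (2020).

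\subsection{Sparse Ensemble with Independent Entries}\label{sub3}

Let $w$ be a bounded complex random variable and let $d$ be a constant. Let $A$ be an $n\times n$ matrix with i.i.d.\ entries, each equal to a copy of $w$ with probability $d/n$ and to $0$ otherwise. The choice $w=1$ gives the directed Erd\H{o}s--R\'enyi graph. Put $\varrho=(d\,\E|w|^2)^{1/2}$.

\begin{theorem}\label{T3}
Assume $\|w\|_\infty<\varrho$ and $d|\E w|\ne\varrho$. Let $j_0=1$ if $d|\E w|<\varrho$, and $j_0=2$ otherwise. Let $z_1,\dots,z_n$ be the eigenvalues of $A$ in order of decreasing modulus. Then, for every $\ep\in(0,\frac12)$,
\[
\PP\Big(\max_{j_0\le j\le n^{1/2-\ep}}\big||z_j|-\varrho\big|\le n^{-1/2+\ep}\Big)\to1 .
\]
In particular, for $w=1$ and every $d>1$, we have $\big||z_2|-\sqrt d\,\big|\le n^{-1/2+\ep}$ with probability tending to one.
\end{theorem}

The value $\varrho$ agrees with the cavity calculation of Neri and Metz (2016). Upper bounds with an error $o(1)$ appear in Bordenave, Coste and Nadakuditi (2023) and Coste (2023). Sah, Sahasrabudhe and Sawhney (2023) prove that the empirical spectral distribution converges when $w=1$.

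\medskip

\noindent\textbf{Strategy of the proofs}. We reveal $\pi$ one value at a time and apply Lemma \ref{schur} at each step. This writes $\det(I-zBP)$ as a product of pivots $1-s$, and it produces a Markov chain of matrices $S_m$ of decreasing size $m$. The vectors $u$ and $v$ in a step are independent and isotropic, however sparse $B$ is. As a result, $\tr S_mS_m^*$ follows a closed Riccati equation. The errors in this equation are small for $1-|z|\ge N^{-1/2+\ep}$ provided that $\tr(S_mS_m^*)^2\le N^{1+\ep}$, and the leading drift of this second trace is negative. The large entries of $S_m$ come from short walks in the graph and are subtracted explicitly. These facts are combined in one supermartingale (Proposition \ref{main}), which is the main part of the work. It keeps every pivot away from zero, and the upper bound follows by the argument principle. For the lower bound, we show that the logarithm of the determinant is too rough to be analytic in a small disc centered on the unit circle.

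\medskip

\noindent\textbf{Comments}:

1. The exponent $1/2$ cannot be improved in Theorem \ref{T3}, in the following sense. For $w=1$ our proof is uniform for $d$ in compact subsets of $(1,\infty)$. No such uniform statement can hold with an error $o(n^{-1/2})$, because the laws of $A$ for the parameters $d$ and $d+n^{-1/2}$ are contiguous.

2. Some bound on the individual entries is needed in Theorem \ref{T1}. If $B$ is diagonal and a positive fraction of its entries exceed $1+\kappa$, then a fixed point of $\pi$ creates an outlier with probability bounded away from zero.

3. We do not obtain a limiting distribution. For regular digraphs we expect a Gumbel law, as for truncated unitary matrices. This would imply that $|z_2|>\sqrt d$ with probability tending to one. Our estimates do not determine the sign of $|z_2|-\sqrt d$.

4. Several ideas are borrowed. Bourgade et al.\ (2008) factor the characteristic polynomial of a Haar unitary matrix one column at a time. Following a resolvent along a flow is the method of characteristics; see von Soosten and Warzel (2019) and Cipolloni, Erd\H{o}s and Xu (2023). Sah, Sahasrabudhe and Sawhney (2023) also reveal a sparse matrix in stages. The use of $\det(I-zA)$ to exclude outliers comes from Bordenave, Chafa\"{\i} and Garc\'{\i}a-Zelada (2022). Lemma \ref{local} is a version of the tangle-free property of Friedman (2008) and Bordenave (2020), and the exterior powers in Lemma \ref{wedge} are used in a related way by Hall, Puder and Sawin (2018).

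\medskip

Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{P1}, \ref{P2} and \ref{P3}, in this order.

\section{Proofs}

\subsection{The Proof of Theorem \ref{T1}}\label{P1}

Notation: $\|\cdot\|$ is the Euclidean or operator norm, $\|\cdot\|_2$ is the Hilbert--Schmidt norm, and $\one$ is the vector of ones. Constants $C$ and $c$ depend only on $K,\kappa,\ep$, while $C_p$ may also depend on an exponent $p$. We always take $N$ large in terms of all these parameters.

It is enough to treat small $\ep$. Fix $\ep\in(0,\frac1{10})$ and set
\[
\delta=N^{-1/2+\ep},\quad \Lambda=N^{\ep/100},\quad \omega=\Lambda^{-8},\quad m_*=\lfloor\Lambda^{50}\rfloor,\quad \bar T=N^{1+\ep},\quad k=\lceil3/\ep\rceil,
\]
\[
\lambda=1-\kappa,\quad M=(\log N)^K,\quad K_1=5K,\quad L=\Big\lfloor\frac{\log\Lambda}{4\log K_1}\Big\rfloor .
\]
Fix $\nu>0$ so small that $\mu=N^{-\nu}$ satisfies
\[
\mu\ge\Lambda^{-1/4}\quad\mbox{and}\quad \mu^2\ge L^2\lambda^L+N^{-\kappa}.
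\]
The spectral parameter $z$ will lie in the annulus $\mathbb A=\{\delta\le1-|z|\le2k\delta\}$.

\medskip

\noindent\textit{The elimination process.} Order the indices $i$ uniformly at random, independently of $\pi$, and reveal the values $\pi(i)$ in this order. Time $m$ is the moment at which $m$ indices remain, so $m$ decreases from $N$. Let $I_m$ be the set of remaining indices, $J_m=\pi(I_m)$, and $\mathcal F_m$ the information revealed so far. Given $\mathcal F_m$, the restriction of $\pi$ is a uniform bijection from $I_m$ to $J_m$; call its matrix $P_m$. The next pair $(i,j)=(i,\pi(i))$ is uniform on $I_m\times J_m$.

Let $F(z)=\det(I-zBP)$. Applying Lemma \ref{schur} to $zB$ with $u=v=N^{-1/2}\one$ gives a matrix $S_N$ with zero row and column sums. Here the pivot is $1-z\theta$, and $|1-z\theta|\ge\kappa/2$ on $\mathbb A$ by (C3). Suppose that an $I_m\times J_m$ matrix $S=S_m$ with zero row and column sums has been defined. Apply Lemma \ref{schur} with
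\[
u=\sqrt{\frac m{m-1}}\Big(e_i-\frac{\one}m\Big),\qquad v=\sqrt{\frac m{m-1}}\Big(e_j-\frac{\one}m\Big),\qquad s=s_m=u^*Sv=\frac m{m-1}S_{ij}.
\]
The matrix $S'$ has zero row and column sums, and its row $i$ and column $j$ vanish. Deleting these gives $S_{m-1}$. As long as no pivot vanishes,
\begin{equation}\label{factor}
F(z)=F_m(z)\det\big(I-S_m(z)P_m\big),\qquad F_m(z)=(1-z\theta)\prod_{l>m}(1-s_l(z)).
\end{equation}
Given $\mathcal F_m$, the vectors $u$ and $v$ are independent and centered. Each has covariance $(m-1)^{-1}$ times the orthogonal projection onto $\one^\perp$.

For entrywise estimates it is easier to use $G=G_m=S_m+\frac1m\one\one^*$, whose row and column sums equal one. We have $1-s=\frac m{m-1}(1-G_{ij})$ and $Sv-u=\sqrt{m/(m-1)}\,(Ge_j-e_i)$, and similarly for $u^*S-v^*$. Hence (\ref{update}) becomes
\begin{equation}\label{Gupdate}
G'_{ab}=G_{ab}+\frac{G_{aj}G_{ib}}{1-G_{ij}},\qquad a\ne i,\ b\ne j.
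\end{equation}
A prime will always indicate the value at time $m-1$.

\medskip

\noindent\textit{Short walks.} A \emph{walk} of length $\ell\in[1,L]$ from row $a$ to column $b$ is a sequence $a=a_1,b_1,a_2,\dots,a_\ell,b_\ell=b$ such that $B^\circ_{a_tb_t}\ne0$ for all $t$ and $b_t=\pi(a_{t+1})$ for $t<\ell$. Its weight is $z^\ell\prod_tB^\circ_{a_tb_t}$. It is \emph{open} at time $m$ if $a\in I_m$, $b\in J_m$ and $a_2,\dots,a_\ell\notin I_m$.

Let $W_{ab}$ be the total weight of the open walks from $a$ to $b$, and write $W=W_m$ for this matrix. Let $d_m(a,b)$ be the smallest length of such a walk, or $\infty$ if there is none. We call $(a,b)$ \emph{close} if $d_m(a,b)<\infty$. Put
\[
Y_m=\sum_{a\in I_m,\,b\in J_m}(2K_1)^{-d_m(a,b)}.
\]
All these quantities are $\mathcal F_m$-measurable. We call the step at time $m$ \emph{regular} if at most one open walk joins $i$ to $j$.

\begin{lemma}\label{local}
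Let $\Omega$ be the event that all steps are regular and that the following hold for all $m$.

\noindent (i) For each $\ell\le L$ and $a\in I_m$, at most $M(\log N)^2K_1^\ell$ columns $b$ satisfy $d_m(a,b)\le\ell$. The same is true with rows and columns exchanged. Each pair $(a,b)$ is joined by at most two open walks of length $\ell$.

\noindent (ii) $\sum_{l\ge m}Y_l/l^2\le\log\log N$.

\noindent Then $\PP(\Omega)\to1$. Moreover, $\E Y_m\le C(m^2+\Lambda m)/N$.
\end{lemma}

\noindent\textbf{Proof.} Consider all walks, open or not, from a fixed row $a$. Explore them breadth first: on reaching a new column $b$, reveal the row $\pi^{-1}(b)$ and call it visited. The row $a$ is also visited. Let $Z_\ell$ be the number of columns reached by walks of length at most $\ell$, and let the degree of a row be its number of nonzero entries in $B^\circ$.

While fewer than $N/2$ rows have been revealed, the degree $X$ of the next one is at most $M$ and has conditional mean at most $2K$. So $e^{X/M}$ has conditional mean at most $e^{4K/M}$. By Markov's inequality, outside an event of probability at most $Le^{-(\log N)^2}$,
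\[
Z_{\ell+1}\le(1+4K)Z_\ell+M(\log N)^2\quad\mbox{for all }\ell<L.
\]
This gives $Z_\ell\le M(\log N)^2K_1^\ell\le\Lambda^{1/2}$. The bound on the conditional mean also gives $\E Z_\ell\le K_1^\ell\deg(a)+1$. The exploration from a column is the same.

View the support of $B^\circ$ as a bipartite graph. Call a revealed row a collision if it lies within distance $4$ of a row visited earlier; this includes finding $a$ again. During the first $\Lambda^{1/2}$ revelations, each is a collision with conditional probability at most $2\Lambda/N$. So two collisions occur with probability $o(1/N)$. With probability tending to one, every starting row therefore has at most one collision, and one of two cases occurs.

In the first case no two visited rows share a column. A walk from $a$ to $b$, read backwards from $b$, is then forced. There is at most one of each length, and at most one that does not revisit $a$.

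In the second case $a$ is not found again, so there is no walk from $a$ to $\pi(a)$. Exactly one pair of rows $a^{(1)},a^{(2)}$, visited in this order, shares columns. A backward walk has a choice only at a shared column, and once it chooses $a^{(1)}$ it is forced until it ends at $a$. It is thus determined by the number $h$ of times it chooses $a^{(2)}$, and its length is strictly increasing in $h\ge1$. So there are at most two walks of each length.

This proves (i). It also proves regularity, since an open walk from $i$ to $\pi(i)$ does not revisit $i$.

Finally, $I_m$ is a uniform $m$-subset independent of $\pi$. A pair $(a,b)$ lies in $I_m\times J_m$ with probability at most $(m/N)^2$ if $b\ne\pi(a)$, and with probability $m/N$ if $b=\pi(a)$. The probability that a walk joins $a$ to $\pi(a)$ is at most $2\Lambda/N$. Hence
\[
\E Y_m\le\frac{m^2}{N^2}\sum_a\sum_{\ell\le L}(2K_1)^{-\ell}\big(K_1^\ell\deg(a)+1\big)+\frac{2\Lambda m}N\le C\,\frac{m^2+\Lambda m}N .
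\]
So $\E\sum_lY_l/l^2\le C$, and (ii) follows from Markov's inequality. \hfill$\blacksquare$

\medskip

The next inequality will be used for each of the quantities that we follow.

\begin{lemma}\label{taylor}
Let $p\ge4$ and $m\ge1$. Let $x$ be a complex number and $\xi$ a bounded complex random variable. Write $[\xi]=m|\E\xi|+(m\E|\xi|^2)^{1/2}$. Then
\[
\E|x+\xi|^p\le\Big(1+\frac1m\Big)|x|^p+C_p\big([\xi]^p+\E|\xi|^p\big).
\]
\end{lemma}

\noindent\textbf{Proof.} By Taylor's formula, the left side is at most
\[
|x|^p+p|x|^{p-1}|\E\xi|+C_p|x|^{p-2}\E|\xi|^2+C_p\E|\xi|^p.
\]
By Young's inequality, each of the two middle terms is at most $\frac1{2m}|x|^p+C_p[\xi]^p$. \hfill$\blacksquare$

\medskip

For $z\in\mathbb A$ and a time $m$, define
\[
T_l=\tr(SS^*)^l,\quad \tau=\frac{T_1}{m-1},\quad D=N(|z|^{-2}-1),\quad \bar\tau=\frac{m-1}{m-1+D},\quad x=\frac{\tau-\bar\tau}{1-\bar\tau}.
\]
Note that $2N\delta\le D\le CN\delta$. Let $R=G-W$. Let $\rho_a=\sum_b|G_{ab}|^2$ and $\tilde\rho_b=\sum_a|G_{ab}|^2$. Fix $p_0\ge4$ with $\lambda^{p_0}\le1/(2K_1)$, and for $p\ge p_0$ put
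\[
\Phi_m(z)=\sum_{a,b}\Big|\frac{R_{ab}}\mu\Big|^p+\sum_a\Big(\frac{\rho_a}\Lambda\Big)^p+\sum_b\Big(\frac{\tilde\rho_b}\Lambda\Big)^p+\Big(\frac{T_2}{\bar T}\Big)^p+\Big|\frac x\omega\Big|^p .
\]
We say that time $m$ is \emph{good} for $z$ if all earlier steps were regular and if (i), (ii) and $\Phi\le1$ hold at all times up to and including $m$. This event belongs to $\mathcal F_m$. A regular step from a good time has $|G_{ij}|\le\lambda+\mu$, so its pivot does not vanish.

\begin{prop}\label{main}
There is a constant $C$, not depending on $p$, such that for all $z\in\mathbb A$ and $p\ge p_0$,
\begin{align}
&\PP\big(\Omega\cap\{m_*\mbox{ is not good for }z\}\big)\le N^C\mu^p,\label{mainA}\\
&\E\big[\|S_{m_*}(z)\|_2^2\,;\ m_*\mbox{ is good for }z\big]\le C\,\frac{m_*^2}{N\delta}.\label{mainB}
\end{align}
\end{prop}

\noindent\textbf{Proof.} In Steps 1--5 we fix a good time $m>m_*$. There $\E$ is the average over $(i,j)\in I_m\times J_m$, and $\E_i$, $\E_j$ are the averages over one index.

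\medskip

\textit{Step 1: Preparation.} By (i), $|W_{ab}|\le C\lambda^{d_m(a,b)}$, and each row or column belongs to at most $\Lambda^{1/2}$ close pairs. Therefore $|G_{ab}|\le C$ and
\begin{equation}\label{Wbounds}
\sum_{a,b}|W_{ab}|^p\le C_pY_m,\qquad \max_a\sum_b|W_{ab}|^p+\max_b\sum_a|W_{ab}|^p\le C_p\Lambda^{1/2}.
\end{equation}
Since $|x|\le\omega$, we have $\tau<1$ and $\tau\le(m-1)/D+\omega$. Put $m^\dagger=N^{1/2+3\ep/4}$. If $m\le m^\dagger$, then $\tau\le2\omega$. If $m>m^\dagger$, then $\|S\|^2\le\bar T^{1/2}\le m\Lambda^{-25}$. As $\|G\|=\max(1,\|S\|)$, in both cases
\begin{equation}\label{norm}
\|S\|^2\le\|G\|^2\le2\omega m .
\end{equation}

Let $\chi=1/(1-s)$ if the step is regular, and $\chi=0$ otherwise. Let $\chi_1=\frac m{m-1}\chi$, which equals $1/(1-G_{ij})$ on a regular step. We write all increments below in terms of $\chi$ and $\chi_1$. On an irregular step the formulas merely assign a nonnegative value to $\Phi_{m-1}$, and the process is then stopped.

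Put $q=|s|+|\chi-1|+1/m$. Then $q\le C$ and $|\chi_1-1|+|G_{ij}|\le Cq$. An irregular pair is close, so $q\le C\big(|G_{ij}|+1/m+1\{(i,j)\mbox{ is close}\}\big)$. Hence
\begin{equation}\label{q}
\E_iq^2\le C\Lambda/m\ \mbox{ for every }j,\qquad \E_jq^2\le C\Lambda/m\ \mbox{ for every }i.
\end{equation}
Finally let $r=\|S^*u\|^2$ and $\tilde r=\|Sv\|^2$. They are independent, have mean $\tau$, and are at most $2\Lambda$.

\medskip

\textit{Step 2: The entries.} Split a walk that is open at time $m-1$ at its passages through $j$ and $i$. This shows that $W'_{ab}-W_{ab}$ is the Taylor polynomial of degree $L$, in $z$, of $W_{aj}W_{ib}/(1-W_{ij})$. On a regular step $W_{ij}$ is zero or a single monomial. By (i), the coefficient of $z^\ell$ in this series is then at most $4\ell^2\lambda^\ell$ in modulus, so the omitted tail is $O(\mu^2)$.

Let $\xi_{ab}=R'_{ab}-R_{ab}$ on a regular step, and $\xi_{ab}=0$ otherwise. By (\ref{Gupdate}),
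\[
|\xi_{ab}|\le C\big(|R_{aj}R_{ib}|+|R_{aj}W_{ib}|+|W_{aj}R_{ib}|+|W_{aj}W_{ib}R_{ij}|+\mu^2\big).
\]
Write $Z=\sum_{a,b}|R_{ab}|^p\le1$. Then (\ref{Wbounds}) gives
\[
\sum_{a,b}\E|\xi_{ab}|^p\le C_p\frac{\Lambda+Y_m}{m^2}Z+C_pN^2\mu^{2p}.
\]

To bound $[\xi_{ab}]$ we treat $G$ and $W$ separately. The increment of $W_{ab}$ is bounded and vanishes unless both $(a,j)$ and $(i,b)$ are close, which has probability at most $\Lambda/m^2$. The increment of $G_{ab}$ is $\chi_1G_{aj}G_{ib}$, where
\[
\E\, G_{aj}G_{ib}=m^{-2},\qquad \E|G_{aj}G_{ib}|^2\le\Lambda^2/m^2.
\]
By (\ref{q}) and the Cauchy--Schwarz inequality, $[\xi_{ab}]\le C\Lambda^{3/2}m^{-1/2}\le\mu^2$. Lemma \ref{taylor} now yields
\begin{equation}\label{S2}
\E Z'\le\Big(1+\frac1m+C_p\frac{\Lambda+Y_m}{m^2}\Big)Z+C_pN^2\mu^{2p}.
\end{equation}

\medskip

\textit{Step 3: The row and column norms.} Let $h_{ia}=(GG^*)_{ia}$. Row $a$ of $G$ changes by $\chi_1G_{aj}(e_i^*G-e_j^*)$, which also removes its entry in column $j$. So
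\[
\rho_a'-\rho_a=2\re\big[\chi_1G_{aj}(h_{ia}-\overline{G_{aj}})\big]+|\chi_1G_{aj}|^2(1+\rho_i-2\re G_{ij}).
\]
This equals
\[
2\re(G_{aj}h_{ia})+|G_{aj}|^2(\rho_i-1)+O\big(q|G_{aj}h_{ia}|+\Lambda q|G_{aj}|^2\big).
\]
We have $\E G_{aj}=\E h_{ia}=1/m$ and $\bar\rho:=\E\rho_i=(T_1+1)/m\le1$. By (\ref{norm}), $\sum_i|h_{ia}|^2\le2\omega m\Lambda$.

Put $\xi_a=\rho_a'-\big(1-\frac{1-\bar\rho}m\big)\rho_a$. Then (\ref{q}) gives
\[
m|\E\xi_a|\le C\big(m^{-1}+\Lambda^{3/2}\omega^{1/2}+\Lambda^{5/2}m^{-1/2}\big)\le1.
\]
Next, $|\xi_a|\le C\big(|G_{aj}h_{ia}|+|G_{aj}|^2(1+\rho_i)+\Lambda/m\big)$. Separating the close pairs from the others, we get
\[
\sum_b|G_{ab}|^4\le C\Lambda^{1/2}+\mu^2\Lambda\le C\mu^2\Lambda.
\]
Since $\E(1+\rho_i)^2\le C\Lambda$, it follows that $m\E\xi_a^2\le C\mu^2\Lambda^2$. Thus $[\xi_a]\le C\mu\Lambda$.

It remains to bound the $p$th moments. Write $U=\sum_a\rho_a^p$. By (\ref{Wbounds}),
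\[
\sum_a\E|G_{aj}|^{2p}(1+\rho_i)^p\le C_p\frac{(1+Y_m)(m+U)}{m^2}.
\]
The matrix $(h_{ia})$ is Hermitian, $|h_{ia}|^p\le\frac12(\rho_i^p+\rho_a^p)$, and for each $a$ at most $2\omega m\Lambda$ indices $i$ have $|h_{ia}|>1$. Hence
\[
\sum_a\E|G_{aj}h_{ia}|^p\le\frac{C_p\Lambda^{1/2}}{m^2}\sum_{i,a}|h_{ia}|^p\le C_p\Lambda^{1/2}\Big(1+\frac{2\omega\Lambda}mU\Big).
\]
As $\omega\Lambda^{3/2}\to0$, Lemma \ref{taylor} yields
\begin{equation}\label{S3}
\E U'\le\Big(1+\frac2m+C_p\frac{1+Y_m}{m^2}\Big)U+C_pN^2(\mu\Lambda)^p .
\end{equation}
The same bound holds for the columns.

\medskip

\textit{Step 4: The trace $T_2$.} The increment of $S$ is $\Delta=\chi\alpha\beta^*-uv^*$, where $\alpha=Sv-u$ and $\beta=S^*u-v$. Note that $\|\alpha\|^2=1+\tilde r-2\re s$ and $\|\beta\|^2=1+r-2\re s$. Put
\[
y=u^*SS^*Sv,\qquad y_2=u^*(SS^*)^2Sv,\qquad \gamma=\|S^*Sv\|+\|SS^*u\|+\Lambda^{1/2}.
\]
Then $\E y=\E y_2=0$, $\E|y|^2=T_3/(m-1)^2$ and $\E|y_2|^2=T_5/(m-1)^2$. From $\|S\|^4\le T_2\le\bar T$ and (\ref{norm}),
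\begin{equation}\label{gam}
\begin{gathered}
\gamma^2\le C\Lambda\bar T^{1/2},\qquad |y|\le C\Lambda^{1/2}\gamma,\qquad |y_2|\le C\Lambda\bar T^{3/4},\\
\E\gamma^2\le C\bar T/m,\qquad \E|y|^2\le C\omega\bar T/m,\qquad \E|y_2|^2\le C\omega\bar T^2/m .
\end{gathered}
\end{equation}

Expand $\tr((S+\Delta)(S+\Delta)^*)^2$ in $\Delta$. Since $\|\Delta\|_2\le C\Lambda$ and $\|S^*\Delta\|_2\le C\Lambda^{1/2}\gamma$,
\[
T_2'-T_2=4\re\tr(S^*SS^*\Delta)+2\|S^*\Delta\|_2^2+2\|\Delta S^*\|_2^2+2\re\tr\big[(S^*\Delta)^2\big]+O(\Lambda^4\gamma).
\]
For the first term, use $\Delta=Svu^*S-Svv^*-uu^*S+(\chi-1)\alpha\beta^*$. For the others, note that $S^*\Delta=\chi S^*Sv\beta^*$ and $\Delta S^*=\chi\alpha u^*SS^*$, up to matrices of Hilbert--Schmidt norm $O(\Lambda)$. We obtain
\begin{align*}
\tr(S^*SS^*\Delta)&=y_2-\|S^*Sv\|^2-\|SS^*u\|^2+O(q|y_2|+q\gamma^2),\\
\|S^*\Delta\|_2^2&=(1+r)\|S^*Sv\|^2+O(\Lambda q\gamma^2+\Lambda^4\gamma),\\
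\|\Delta S^*\|_2^2&=(1+\tilde r)\|SS^*u\|^2+O(\Lambda q\gamma^2+\Lambda^4\gamma),\\
\tr\big[(S^*\Delta)^2\big]&=O(|y|^2+\Lambda^4\gamma).
\end{align*}
Adding these,
\begin{align*}
T_2'-T_2={}&4\re y_2+2(r-1)\|S^*Sv\|^2+2(\tilde r-1)\|SS^*u\|^2\\
&+O\big(q|y_2|+\Lambda q\gamma^2+|y|^2+\Lambda^4\gamma\big).
\end{align*}

By independence, the first line has mean $-4(1-\tau)T_2/(m-1)$. Each summand of $\gamma$ depends on at most one of $i$ and $j$, so (\ref{q}) gives $\E q\gamma^2\le C(\Lambda/m)^{1/2}\bar T/m$. Put $\xi=T_2'-\big(1-\frac{4(1-\tau)}{m-1}\big)T_2$. Then, by (\ref{q}) and (\ref{gam}),
\[
m|\E\xi|\le C\bar T\big((\Lambda\omega)^{1/2}+\Lambda^{3/2}m^{-1/2}+\omega+\Lambda^4(m/\bar T)^{1/2}\big)\le C\Lambda^{-3}\bar T .
\]
Also $|\xi|\le C(|y_2|+\Lambda^4\gamma^2+\bar T/m)$. So (\ref{gam}) gives $|\xi|\le\Lambda^{-3}\bar T$ and
\[
m\E\xi^2\le C(\omega\bar T^2+\Lambda^9\bar T^{3/2}+\bar T^2/m)\le\Lambda^{-6}\bar T^2.
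\]
By Lemma \ref{taylor},
\begin{equation}\label{S4}
\E (T_2')^p\le\Big(1+\frac1m\Big)T_2^p+C_p(\mu\bar T)^p .
\end{equation}

\medskip

\textit{Step 5: The Riccati equation for $T_1$.} On a regular step let $X=S+\chi Svu^*S$. Then $Xv=\chi Sv$, $u^*X=\chi u^*S$ and $S'=(I-uu^*)X(I-vv^*)$. Thus
\[
T_1'=\|X\|_2^2-\|Xv\|^2-\|u^*X\|^2+|u^*Xv|^2,
\]
that is,
\begin{equation}\label{T1inc}
T_1'-T_1=2\re(\chi y)+|\chi|^2\big(r\tilde r-r-\tilde r+|s|^2\big).
\end{equation}
We use this formula on irregular steps as well. By (\ref{q}) and $\E|s|^2=\tau/(m-1)$,
\begin{equation}\label{riccati}
\E(T_1'-T_1)=\tau^2-2\tau+O\Big(\sqrt{\Lambda T_3/m^3}+\tau\sqrt{\Lambda^3/m}\Big).
\end{equation}

Let $t_m=(m-1)\bar\tau$ and $\sigma_m=(m-1)(1-\bar\tau)$. Then $x=(T_1-t_m)/\sigma_m$ and $\sigma_m\ge c\min(m,D)$. Direct computation gives
\[
t_{m-1}-t_m=\bar\tau^2-2\bar\tau+O(1/m),\qquad \frac{\sigma_m}{\sigma_{m-1}}=1+\frac{1-\bar\tau}{m-2},
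\]
\[
(\tau^2-2\tau)-(\bar\tau^2-2\bar\tau)=-\frac{(1-\bar\tau)(2-x)}{m-1}(T_1-t_m).
\]
Hence $x'=\vartheta x+\xi$, where
\[
\vartheta=\Big(1+\frac{1-\bar\tau}{m-2}\Big)\Big(1-\frac{(1-\bar\tau)(2-x)}{m-1}\Big)\in[0,1],\qquad
\xi=\frac{T_1'-T_1-(\tau^2-2\tau)+O(1/m)}{\sigma_{m-1}} .
\]
From (\ref{T1inc}), (\ref{riccati}) and $|y|\le2\Lambda\|S\|\le C\Lambda\sqrt m$,
\[
[\xi]+\max_{i,j}|\xi|\le C\,\frac{\sqrt{\Lambda T_3/m}+\Lambda^2\sqrt m}{\min(m,D)} .
\]
The second term on the right is $O(\Lambda^{-23})$, because $m_*\le m\le N$ and $D\ge N^{1/2+\ep}$. For the first term, if $m>m^\dagger$, use $T_3\le\bar T^{3/2}$ to get $O(\Lambda^{1/2}N^{-3\ep/8})$. If $m\le m^\dagger$, use $T_3\le T_1^3\le(2\omega m)^3$ to get $O(\Lambda^{1/2}\omega^{3/2})$. All these bounds are at most $\mu\omega$. By Lemma \ref{taylor},
\begin{equation}\label{S5}
\E|x'|^p\le\Big(1+\frac1m\Big)|x|^p+C_p(\mu\omega)^p .
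\end{equation}

\medskip

\textit{Step 6: Conclusion.} By (\ref{S2}), (\ref{S3}), (\ref{S4}) and (\ref{S5}), at every good time $m>m_*$,
\[
\E(\Phi_{m-1}\mid\mathcal F_m)\le g_m\Phi_m+N^3\mu^p,\qquad g_m=1+\frac2m+C_p\frac{\Lambda+Y_m}{m^2}.
\]

At time $N$, formula (\ref{update}) and (C1) show that $S_N-zB$ has rank at most two, norm at most $(\log N)^C$, and entries at most $(\log N)^C/N$. Also $W_N=zB^\circ$. So $|R_{ab}|\le2\mu^2$, all $\rho_a$ and $\tilde\rho_b$ are at most $(\log N)^C$, and $T_2\le N(\log N)^C$. Both $T_1$ and $t_N$ equal $N|z|^2+O((\log N)^C)$. Therefore $\Phi_N\le N^3\mu^p$.

Stop the process at the first time that is not good, or at $m_*$. The stopped process
\[
\Phi_m\prod_{l>m}g_l^{-1}-(N-m)N^3\mu^p
\]
is a supermartingale as $m$ decreases. By (ii), $\prod_{l>m}g_l\le N^3$ up to the stopping time. On $\Omega$, a time can fail to be good only because $\Phi$ has exceeded one. Markov's inequality now gives (\ref{mainA}).

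For (\ref{mainB}), return to (\ref{riccati}). We have $T_3\le\|S\|^2T_1^2\le2\omega mT_1^2$ and $\tau\le(m-1)/D+\omega$. So at a good time
\[
\E(T_1'\mid\mathcal F_m)\le\Big(1-\frac2{m-1}+\frac1D+\frac{C\Lambda^{-3}}m\Big)T_1 .
\]
The product of these factors over $m_*<m\le\lfloor D\rfloor$ is at most $C(m_*/D)^2$. If the time $\lfloor D\rfloor$ is good, then $T_1\le D$ at that time. This proves (\ref{mainB}). \hfill$\blacksquare$

\medskip

For the lower bound we need two more facts. In both, $\pi$ is a uniform permutation of $m$ points and $P$ is its matrix.

\begin{lemma}\label{wedge}
Let $S$ be an $m\times m$ matrix with zero row and column sums, and assume $\tau=\|S\|_2^2/(m-1)\le1/4$. Then $\E|\tr SP|^2=\tau$ and $\E|\det(I-SP)-1+\tr SP|^2\le4\tau^2$.
\end{lemma}

\noindent\textbf{Proof.} Restrict $S$ and $P$ to $\one^\perp$ and write $\det(I-SP)=\sum_l(-1)^l\tr(\wedge^lS\wedge^lP)$. The exterior powers of the standard representation of the symmetric group are irreducible [Fulton and Harris (1991), Proposition 3.12]. By Schur orthogonality, the $l$th term has second moment $\|\wedge^lS\|_2^2/\binom{m-1}l$. This equals $\tau$ for $l=1$, and it is at most $\tau^l$ by Maclaurin's inequality for the squared singular values. Sum the $L^2$ norms over $l\ge2$. \hfill$\blacksquare$

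\begin{lemma}\label{bolt}(Bolthausen, 1984)
Let $(a_{ij})$ be a real $m\times m$ matrix with zero row and column sums, and let $\sigma^2=\sum a_{ij}^2/(m-1)>0$. The Kolmogorov distance between the law of $\sigma^{-1}\sum_ia_{i\pi(i)}$ and $N(0,1)$ is at most an absolute constant times $\sum|a_{ij}|^3/(m\sigma^3)$.
\end{lemma}

\noindent\textbf{Proof of Theorem \ref{T1}}. The zeros of $F$ are the reciprocals of the nonzero eigenvalues of $BP$.

\medskip

\textit{Step 1: All $z$ simultaneously.} Take an $N^{-3}$-net of $\mathbb A$ with at most $N^7$ points. Choose $p$ so large that the right side of (\ref{mainA}) is at most $N^{-8}$. Let $\Omega_1$ be the event that $\Omega$ holds and that $m_*$ is good for every point of the net. Then $\PP(\Omega_1)\to1$.

Let $\mathbb A_m$ consist of the points of $\mathbb A$ at distance at least $(N-m)\delta/N$ from its boundary. We claim that, on $\Omega_1$ and for $m\ge m_*$, the matrix $G_m(z)$ is analytic on $\mathbb A_m$ and $|R_{ab}|\le2\mu$ there. This is true for $m=N$.

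Suppose it holds at time $m$. Then $|G_{ij}|\le\lambda+2\mu$ on $\mathbb A_m$. By (\ref{Gupdate}), each $R'_{ab}$ is analytic and bounded by $C$ on $\mathbb A_m$. By Cauchy's estimate, its derivative is at most $CN/\delta\le N^2$ on the $N^{-3}$-neighborhood of $\mathbb A_{m-1}$. Comparison with the nearest point of the net gives $|R'_{ab}|\le\mu+1/N$ on $\mathbb A_{m-1}$, which proves the claim.

In particular, on $\Omega_1$ and on the annulus $\mathbb A'=\{2\delta\le1-|z|\le4\delta\}$, the matrix $S_{m_*}(z)$ is analytic with bounded entries, and $|s_m(z)|<1$ for all $m>m_*$.

\medskip

\textit{Step 2: The upper bound.} By (\ref{mainA}) and (\ref{mainB}),
\[
\E\big[\|S_{m_*}(z)\|_2^2\,;\,\Omega_1\big]\le Cm_*^2/(N\delta)\quad\mbox{for every }z\in\mathbb A'.
\]
On $\Omega_1$ the function $\|S_{m_*}(z)\|_2^2$ is subharmonic in $\mathbb A'$, and this annulus has area $O(\delta)$. Apply the sub-mean value inequality on discs of radius $\delta$ centered on the circle $\Gamma=\{|z|=1-3\delta\}$. We get
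\[
\E\Big[\max_{z\in\Gamma}\|S_{m_*}(z)\|_2^2\,;\,\Omega_1\Big]\le\frac{Cm_*^2}{N\delta^2}\le CN^{-\ep}.
\]
So, with probability tending to one, $\|S_{m_*}\|<1$ on $\Gamma$. In that case $\det(I-S_{m_*}P_{m_*})$ and all the pivots $1-s_m$ are nonzero on $\Gamma$ and have winding number zero. By (\ref{factor}), $F$ has as many zeros in $|z|\le1-3\delta$ as $1-z\theta$ has, namely $j_0-1$. Hence
\begin{equation}\label{upper}
\PP\big(|z_{j_0}|\le1+4\delta\big)\to1 .
\end{equation}

\medskip

\textit{Step 3: A finite difference of $S$ is large.} Fix $\zeta$ with $|\zeta|=1$; all estimates below are uniform in $\zeta$. Put $\zeta_l=\bar\zeta(1-l\delta)$ for $1\le l\le2k$, and take $m=\lfloor N\delta/\log N\rfloor$. By Lemma \ref{local} and Proposition \ref{main}, with probability tending to one the time $m$ is good for all $\zeta_l$ and $Y_m\le N^{3\ep}$. We condition on $\mathcal F_m$ and assume this event.

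Write $T=m/\log N$. Since $|\tau-\bar\tau|\le\omega$,
\begin{equation}\label{profile}
\|S_m(\zeta_l)\|_2^2=\frac{1+o(1)}{2l}\,T,\qquad1\le l\le2k .
\end{equation}
For $1\le l\le k$ let $V_l=\sum_{h=0}^k(-1)^h\binom khS_m(\zeta_{l+h})$. We claim that $\max_l\|V_l\|_2^2\ge cT$.

Let $Q$ be the matrix polynomial of degree less than $k$ with $Q(l)=S_m(\zeta_l)$ for $l\le k$. Then $\|S_m(\zeta_l)-Q(l)\|_2\le C\max_h\|V_h\|_2$ for all $l\le2k$. The function $\|Q(l)\|_2^2$ is a polynomial in $l$ of degree at most $2k-2$, so its difference of order $2k-1$ vanishes. The corresponding difference of $1/l$ on $\{1,\dots,2k\}$ is $\pm1/(2k)$. Comparison with (\ref{profile}) proves the claim.

Fix an $l$ for which $V=V_l$ satisfies $\|V\|_2^2\ge cT$. The entries of $V$ are $O(1)$ at close pairs and $O(\mu)$ elsewhere. There are at most $(2K_1)^LY_m\le N^{4\ep}$ close pairs. So $\sum|V_{ab}|^3\le C(\mu T+N^{4\ep})$. Apply Lemma \ref{bolt} to the real or the imaginary part of $V$, whichever is larger. Then $\sigma^2\ge c/\log N$ and the Kolmogorov distance tends to zero. Therefore
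\begin{equation}\label{anti}
\sup_{t\in\mathbb C}\PP\big(|\tr VP_m-t|\le(\log N)^{-3/4}\ \big|\ \mathcal F_m\big)\to0 .
\end{equation}

\medskip

\textit{Step 4: The lower bound.} For a function $g$ put
\[
\mathcal D(g)=\prod_{h=0}^kg(\zeta_{l+h})^{(-1)^h\binom kh}.
\]
Let $f(z)=\det(I-S_m(z)P_m)$. By Lemma \ref{wedge} and (\ref{profile}), $f\to1$ in probability at each of the $2k$ points, and
\begin{equation}\label{Df}
\mathcal D(f)=1-\tr VP_m+O_P(1/\log N).
\end{equation}
The pivots at $\zeta_1$ have modulus at least $c$. So $|F(\zeta_1)|\ge e^{-CN}$ with probability tending to one. Also $|F(z)|\le(1+2M)^N\le e^{N^2}$ for $|z|\le2$.

Suppose in addition that $F$ has no zero in the disc $|z-\bar\zeta|\le\delta N^\ep$. By the Borel--Carath\'eodory inequality and Cauchy's estimate, the $k$th derivative of $\log F$ is at most $CN^2(\delta N^\ep)^{-k}$ in the concentric disc of half the radius. Its $k$th difference with step $\delta$ is then $O(N^{2-k\ep})=O(1/N)$. Thus $\mathcal D(F)=1+O(1/N)$.

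Since $\mathcal D(F)=\mathcal D(F_m)\mathcal D(f)$, equation (\ref{Df}) now forces
\[
\tr VP_m=1-\mathcal D(F_m)^{-1}+O_P(1/\log N).
\]
The number $\mathcal D(F_m)$ is $\mathcal F_m$-measurable, so by (\ref{anti}) this has probability tending to zero. Hence, with probability tending to one, $F$ has a zero in the disc, and $BP$ has an eigenvalue within $2N^{-1/2+2\ep}$ of $\zeta$. As $\ep$ is arbitrary, (b) follows.

Finally let $\ep\in(0,\frac12)$ be as in the theorem and put $\eta=N^{-1/2+\ep}$. By (b) and Fubini's theorem, with probability tending to one at least half of the unit circle lies within distance $\eta$ of the spectrum. A single eigenvalue accounts for an arc of length at most $3\eta$. So at least $1/\eta$ eigenvalues have modulus at least $1-\eta$. Together with (\ref{upper}), applied with a smaller $\ep$, this proves (a). \hfill$\blacksquare$

\subsection{The Proof of Theorem \ref{T2}}\label{P2}

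Take $B=B^\circ=d^{-1/2}HH^*$. Every row and column of $B$ has $d$ nonzero entries, all equal to $d^{-1/2}<1$. Thus $\sum|B_{ab}|^2=N$ and $\|B\|=\theta=\sqrt d>1$, so (C1)--(C3) hold with $j_0=2$. The matrices $\sqrt d\,BP=HH^*P$ and $A=H^*PH$ have the same nonzero eigenvalues, with multiplicity. Part (a) of Theorem \ref{T1}, with $\ep/2$ in place of $\ep$, gives the result for (\ref{trunc}).

Each simple $d$-regular digraph arises from exactly $(d!)^{2n}$ permutations. So the uniform simple digraph is the model (\ref{trunc}) conditioned to have no loops or multiple edges. For fixed $d$, the probability of this event converges to a positive limit [Bender (1974)]. Events of probability tending to one therefore keep this property under the conditioning. \hfill$\blacksquare$

\subsection{The Proof of Theorem \ref{T3}}\label{P3}

For each ordered pair of vertices, take independently a Poisson number of edges with mean $d/(n-d)$. Give each edge an independent copy of $w$ as its weight, and let $\hat A$ be the weighted adjacency matrix. Conditioned on the absence of multiple edges, $\hat A$ has the law of $A$. The probability of this event tends to $e^{-d^2/2}$, so it suffices to prove the theorem for $\hat A$.

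Let $N$ be the number of edges. Cut each edge into a head and a tail, and attach its weight to the tail. Given the in-degrees and out-degrees, a multigraph has probability inversely proportional to the product of the factorials of its edge multiplicities. This is the law obtained by matching heads to tails with a uniform bijection $\pi$. We may take the weights $w_b$ of the tails to be i.i.d.\ and independent of $\pi$.

Let $H_-$ and $H_+$ be the $N\times n$ matrices recording the vertex of each head and of each tail. Then $\hat A=H_+^*\operatorname{diag}(w_b)PH_-$. This matrix has the same nonzero eigenvalues as $\hat BP$, where
\[
\hat B=H_-H_+^*\operatorname{diag}(w_b).
\]
Thus $\hat B_{ab}=w_b$ if head $a$ and tail $b$ belong to the same vertex, and $\hat B_{ab}=0$ otherwise.

The number of such pairs $(a,b)$ and the sums $\sum|\hat B_{ab}|^2$ and $\sum\hat B_{ab}$ are bounded-weight counts of paths with two edges. Their means are $nd^2$, $nd^2\E|w|^2$ and $nd^2\E w$, up to $O(1)$. Paths that use disjoint ordered pairs of vertices contribute independently, and the expected number of overlapping pairs of paths is $O(n)$. So the three variances are $O(n)$. Since $N=dn+O_P(\sqrt n)$,
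\[
\hat\varrho:=\Big(\frac1N\sum_{a,b}|\hat B_{ab}|^2\Big)^{1/2}=\varrho+O_P(n^{-1/2}),\qquad \frac1N\sum_{a,b}\hat B_{ab}=d\,\E w+O_P(n^{-1/2}).
\]
With probability tending to one, all degrees are at most $\log n$. Then the norm, the row sums and the column sums of $\hat B$ are at most $\|w\|_\infty\log n$ in modulus.

By the two hypotheses of the theorem, there are constants $K$ and $\kappa$ such that $B=B^\circ=\hat B/\hat\varrho$ satisfies (C1)--(C3), with the stated value of $j_0$, with probability tending to one. Condition on the degrees and the weights, and apply part (a) of Theorem \ref{T1} with $\ep/2$. Multiplying by $\hat\varrho=\varrho+O_P(n^{-1/2})$ completes the proof. \hfill$\blacksquare$

\section*{References}
\begingroup\small
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Alt, J., Erd\H{o}s, L. and Kr\"uger, T. (2021). Spectral radius of random matrices with independent entries. \emph{Probab. Math. Phys.} 2, 221--280.

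Bender, E. A. (1974). The asymptotic number of non-negative integer matrices with given row and column sums. \emph{Discrete Math.} 10, 217--223.

Bolthausen, E. (1984). An estimate of the remainder in a combinatorial central limit theorem. \emph{Z. Wahrsch. Verw. Gebiete} 66, 379--386.

Bordenave, C. (2020). A new proof of Friedman's second eigenvalue theorem and its extension to random lifts. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53, 1393--1439.

Bordenave, C., Chafa\"{\i}, D. and Garc\'{\i}a-Zelada, D. (2022). Convergence of the spectral radius of a random matrix through its characteristic polynomial. \emph{Probab. Theory Related Fields} 182, 1163--1181.

Bordenave, C., Coste, S. and Nadakuditi, R. R. (2023). Detection thresholds in very sparse matrix completion. \emph{Found. Comput. Math.} 23.

Bordenave, C., Qiu, Y. and Zhang, Y. (2020). Spectral gap of sparse bistochastic matrices with exchangeable rows. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56, 2971--2995.

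Bourgade, P., Hughes, C. P., Nikeghbali, A. and Yor, M. (2008). The characteristic polynomial of a random unitary matrix: a probabilistic approach. \emph{Duke Math. J.} 145, 45--69.

Chafa\"{\i}, D., Garc\'{\i}a-Zelada, D. and Xu, Y. (2025). On the spectral radius of the ratio of Girko matrices. arXiv:2510.18669.

Chen, C.-F., Garza-Vargas, J., Tropp, J. A. and van Handel, R. (2024). A new approach to strong convergence. arXiv:2405.16026.

Cipolloni, G., Erd\H{o}s, L. and Xu, Y. (2023). Universality of extremal eigenvalues of large random matrices. arXiv:2312.08325.

Coste, S. (2021). The spectral gap of sparse random digraphs. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57, 644--684.

Coste, S. (2023). Sparse matrices: convergence of the characteristic polynomial seen from infinity. \emph{Electron. J. Probab.} 28.

Coste, S., Lambert, G. and Zhu, Y. (2024). The characteristic polynomial of sums of random permutations and regular digraphs. \emph{Int. Math. Res. Not.} 2024.

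Friedman, J. (2008). A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.} 195.

Fulton, W. and Harris, J. (1991). \emph{Representation Theory: A First Course}. Springer.

Hall, C., Puder, D. and Sawin, W. F. (2018). Ramanujan coverings of graphs. \emph{Adv. Math.} 323, 367--410.

He, Y. (2023). Edge universality of sparse Erd\H{o}s--R\'enyi digraphs. arXiv:2304.04723.

Huang, J., McKenzie, T. and Yau, H.-T. (2024a). Optimal eigenvalue rigidity of random regular graphs. arXiv:2405.12161.

Huang, J., McKenzie, T. and Yau, H.-T. (2024b). Ramanujan property and edge universality of random regular graphs. arXiv:2412.20263.

Jiang, T. and Qi, Y. (2017). Spectral radii of large non-Hermitian random matrices. \emph{J. Theoret. Probab.} 30, 326--364.

Kostlan, E. (1992). On the spectra of Gaussian matrices. \emph{Linear Algebra Appl.} 162--164, 385--388.

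Neri, I. and Metz, F. L. (2016). Eigenvalue outliers of non-Hermitian random matrices with a local tree structure. \emph{Phys. Rev. Lett.} 117, 224101.

Parzanchevski, O. (2020). Ramanujan graphs and digraphs. In \emph{Analysis and Geometry on Graphs and Manifolds}. Cambridge University Press.

Rider, B. (2003). A limit theorem at the edge of a non-Hermitian random matrix ensemble. \emph{J. Phys. A} 36, 3401--3409.

Sah, A., Sahasrabudhe, J. and Sawhney, M. (2023). The limiting spectral law for sparse iid matrices. arXiv:2310.17635.

Tracy, C. A. and Widom, H. (1994). Level-spacing distributions and the Airy kernel. \emph{Comm. Math. Phys.} 159, 151--174.

Tracy, C. A. and Widom, H. (1996). On orthogonal and symplectic matrix ensembles. \emph{Comm. Math. Phys.} 177, 727--754.

Vianna, G. (2026). Hard-edge determinant fields and second-moment universality for random matrix ratios. arXiv:2608.27641.

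von Soosten, P. and Warzel, S. (2019). Random characteristics for Wigner matrices. \emph{Electron. Commun. Probab.} 24.

\endgroup

\end{document}
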